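# Harer-type stability for Hurwitz spaces, with slope 1/3

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the $i$-th integral homology of the space of connected, simply branched, degree $d$ covers of a disc with $n$ branch points is stable for $n\ge 3i+2d$. This is the slope $1/3$ conjectured by Ma. It follows that the Hurwitz space of simply branched genus $g$ covers of $\mathbb P^1$ has no rational cohomology in degrees $0<i\le(2g-2)/3$, whatever the degree of the cover.

## 1. Introduction

Let $G$ be a finite group generated by a conjugacy class $c$ of involutions. The braid group $B_n$ acts on $c^n$ by the moves $(s,u)\mapsto(sus,s)$. This defines a finite cover $\mathrm{Hur}_n$ of the space $\mathrm{Conf}_n$ of $n$ unordered points in $\mathbb C$. Let $\mathrm{CHur}_n\subset \mathrm{Hur}_n$ correspond to the tuples that generate $G$. Appending a fixed $t\in c$ gives the *stabilization map* $\mathrm{CHur}_n\to\mathrm{CHur}_{n+1}$.

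The classical case is $G=S_d$ with $c$ the transpositions. Then $\mathrm{CHur}_n$ parametrizes connected, simply branched, degree $d$ covers of a disc, with one boundary fibre numbered.

### Previous results in the classical case

* Ellenberg, Venkatesh and Westerland [EVW] proved rational stability under a non-splitting condition, which fails for $d\ge4$.
* Landesman and Levy [LL] proved integral stability for all $d$, and indeed for all finite racks. They also computed the stable homology with $|G|$ inverted. Their range depends on $d$, and for $H_2$ it is exponential in $\binom d2$.
* Ma [Ma] obtained better rational slopes, still depending on $d$, such as $9/29$ for $d=3$. They give error exponents $0.886$, $0.917$, $0.947$ in the count of function fields of degree $5$, $6$, $7$ with squarefree discriminant. Ma conjectures stability with slope $1/3$, that is, $2/3$ in the genus [Ma, Conjecture 1.11].
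* Wen [W] obtained genus bounds independent of $d$ for rational $H_1$ and $H_2$, namely $g\ge9$ for $H_2$. With [DP], [Mu] and three special cases, this proved the Picard rank conjecture.

None of these gives a positive slope independent of $d$.

### New results

**Theorem A.** *Let $d\ge2$, $G=S_d$, and let $c$ be the transpositions. The stabilization map*
$$H_i(\mathrm{CHur}_n;\mathbb Z)\to H_i(\mathrm{CHur}_{n+1};\mathbb Z)$$
*is surjective for $n\ge3i+2d-2$ and bijective for $n\ge 3i+2d$.*

*For the reflections in the dihedral group of order $2\ell$, with $\ell$ an odd prime, it is bijective for $n\ge3i+6$.*

The bound $3i+2d$ cannot be replaced by $3i+2d-1$: for $d=3$, Ma's computations show that rational $H_1$ stabilizes exactly at $n=9$ [Ma, §1.1].

Theorem A is a case of a more general result. Let $h$ be the greatest length of a chain $1=G_0<\dots<G_h=G$ of subgroups generated by subsets of $c$. For a field $k$, put
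$$\Lambda=k\langle c\rangle/\big(s\cdot s,\ \ s\cdot u-(sus)\cdot s\ :\ s,u\in c\big),$$
graded by word length. Let $f$ be its top degree, which does not depend on $k$. A word with a repeated letter vanishes in $\Lambda$, so $1\le f\le|c|$.

**Theorem B.** *Put $\mu=3$ if $\Lambda$ is Koszul over every field, and $\mu=f+2$ otherwise. Stabilization on $H_i(\mathrm{CHur}_n;\mathbb Z)$ is surjective for $n\ge\mu i+h+f$ and bijective for $n\ge\mu(i+1)+h+f-1$.*

Let $\mathcal H_{d,g}$ be the moduli stack of connected, simply branched covers of degree $d$ and genus $g$ of an unparametrized $\mathbb P^1$.

**Corollary C.** *For $d\ge3$, we have $H^i(\mathcal H_{d,g};\mathbb Q)=0$ whenever $0<i\le(2g-2)/3$.*

This is the familiar stable range for the moduli space of curves. For $i=2$ it lowers Wen's bound from $g\ge9$ to $g\ge4$. Corollary D in §6 gives the error exponent $5/6+\varepsilon$ over large finite fields, for every $d\ge3$.

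### The method

Przytycki and Yang [PY] compare two chain maps on a rack complex. The *repeater* writes one label several times, and the *symmetrizer* sums this over all labels. The comparison uses homotopies that insert a letter, together with a transitivity property.

Here the map that appends $(t,t)$ resembles the repeater. We enlarge the chain complex so that each pair $(s,s)$ is represented by one letter $y_s$, which can be inserted anywhere. On a connected cover, transitivity leaves only the sum $\sum_s y_s$ invariant, and explicit homotopies contract all complementary directions (Proposition 5). We never divide by $|c|$, so the result is integral.

Propositions 6 and 7 extend estimates of [W] to the enlarged complex. Wen also uses $\Lambda$ and insertions of pairs. The Koszulness of $\Lambda$ for $S_d$ is due to Bianchi [B]. The homotopy in Proposition 7 is of the kind used in [EVW].

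## 2. The enlarged complex

Fix a field $k$ and $t\in c$, and put $\kappa=h+f$. Note that $\mu\ge3$.

Our complexes have a weight $n$ and a homological degree $i$, and we write $H_{n,i}$ for their homology. They are finite-dimensional in each weight. Hence a vanishing range for an associated graded complex implies the same range for the filtered complex. We use this without comment.

### A bialgebra

For each $s\in c$ take three letters:

| letter | weight | degree | monodromy |
|---|---|---|---|
| $x_s$ | 1 | 1 | $s$ |
| $y_s$ | 2 | 1 | $1$ |
| $z_s$ | 2 | 2 | $1$ |

Let $X,Y,Z$ be their spans, and let $\mathsf H=T(X\oplus Y\oplus Z)$ be the tensor algebra. A word $w$ has a degree $|w|$ and a monodromy $\bar w\in G$, the product of the monodromies of its letters. The group $G$ acts by conjugating subscripts. Tensor powers of $\mathsf H$ are algebras under the rule
$$(a\otimes b)(a'\otimes b')=(-1)^{|b||a'|}\,a\,(\bar b\cdot a')\otimes bb'.$$

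For parameters $\alpha,\beta\in\{0,1\}$, define an algebra map $\Delta:\mathsf H\to\mathsf H\otimes\mathsf H$ and an odd derivation $\delta$. The letters $x_s$ and $y_s$ are primitive and killed by $\delta$, while
$$\Delta z_s=z_s\otimes1+1\otimes z_s+\alpha\,x_s\otimes x_s,\qquad \delta z_s=\beta\, y_s.$$
Both maps are $G$-equivariant and preserve monodromy, since $s^2=1$. Checking on letters shows that $\mathsf H$ is a dg coalgebra.

### Cobar complexes

For dg subcoalgebras $L,R\subset\mathsf H$ containing $1$, set
$$C(L,R)=\bigoplus_{r\ge0}L\otimes\mathsf H_+^{\otimes r}\otimes R,$$
where $\mathsf H_+$ is spanned by the nonempty words. A tensor $u$ with $r=r(u)$ middle factors has homological degree $i=|u|-r\ge0$. The differential is
$$D=b+(-1)^r\delta,\qquad b=\sum_{j=0}^{r+1}(-1)^j\Delta_j,$$
where $\Delta_j$ applies $\Delta$ to factor $j$.

The cobar construction $\hat A=C(k,k)$ is a dg algebra, with product $u\cdot v=(-1)^{|u|r(v)}u\otimes v$. We write $[w]$ for $w\in\mathsf H_+$ regarded as an element of $\hat A$ with $r=1$. In the usual notation for twisted tensor products [HMS], $C(L,R)=L\otimes_\tau\hat A\otimes_\tau R$.

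The *support* of a tensor of words is the subgroup generated by the subscripts of the $x$-letters in its middle factors. The terms of the differential of $\hat A$ preserve or enlarge the support, and they preserve it when $\alpha=0$. So the tensors with support $G$ span a dg ideal $\hat I\subset\hat A$. Put
$$\hat I(L,R)=L\otimes_\tau\hat I\otimes_\tau R.$$

Let $A\subset\hat A$ and $I\subset\hat I$ be the parts involving only $x$-letters. The weight $n$ part of $A$ is the Fox–Neuwirth (or Salvetti) complex of $B_n$ with coefficients in $k[c^n]$ [ETW, §§3–4]. Its product is induced by the inclusions $B_n\times B_{n'}\subset B_{n+n'}$. Thus
$$H_{n,i}(A)=H_i(\mathrm{Hur}_n;k),\qquad H_{n,i}(I)=H_i(\mathrm{CHur}_n;k),\tag{1}$$
and stabilization is right multiplication by $[x_t]$, up to sign.

**Lemma 1.** *Let $\alpha=\beta=1$. The inclusions $A\to\hat A$ and $I\to\hat I$ are quasi-isomorphisms, and $D[z_s]=[x_s]^2-[y_s]$.*

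*Proof.* The formula is immediate. Filter $\hat A/A$ or $\hat I/I$ by $r$, so that only $\pm\delta$ remains. The result is a direct sum of positive tensor powers of the acyclic complex $kz\to ky$. ∎

From now on $R=T(X\oplus Z)$. This is a dg subcoalgebra when $\beta=0$. Let $B$ be its cobar construction for $\alpha=1$.

**Lemma 2.** *For a right dg $B$-module $N$ in nonnegative weights,*
$$\dim H_{n,i}(N)\le\dim\big(H(N\otimes_\tau R)\otimes H(B)\big)_{n,i}.$$

*Proof.* The standard map $N\otimes_\tau R\otimes_\tau B\to N$ is a quasi-isomorphism [HMS]. Filter its source by the weight of the last factor. ∎

## 3. Two estimates

In this section $\alpha=\beta=0$. The number $m$ of $y$-letters is then an additional grading.

Identify the graded dual $\mathfrak A$ of $\mathsf H$ with the span of all words. Its product $u*v$ is the sum of all shuffles of $u$ and $v$, with Koszul signs. In each shuffle the letters of $v$ are unchanged. A letter of $u$ is acted on by the inverse monodromy of the part of $v$ preceding it.

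The dual $\mathfrak S$ of $T(Y)$ is the ordinary shuffle algebra on odd letters. With deconcatenation as coproduct, it is a graded-commutative Hopf algebra. Its degree one elements square to zero.

**Lemma 3.** *Let $Q$ be a tensor power of $\mathfrak S$, and let $e_1,\dots,e_p\in Q$ be linearly independent of degree one. Then $Q$ is free over the exterior algebra $E$ on $e_1,\dots,e_p$.*

*Proof.* Consider the map that deletes the first letter of a word if it is $y_s$, and sends all other words to zero. It is an odd derivation of $\mathfrak S$. Linear combinations of these maps on the tensor factors give odd derivations $\eta_j$ of $Q$ with $\eta_j(e_j)=1$ and $\eta_j(e_l)=0$ for $l\ne j$.

Now $\eta_1e_1+e_1\eta_1=\mathrm{id}$. So multiplication by $e_1$ is exact, and $Q$ is free over $k[e_1]/(e_1^2)$. Therefore
$$\mathrm{Tor}^E(k,Q)=\mathrm{Tor}^{E/(e_1)}(k,Q/e_1Q).$$
The other $\eta_j$ descend to $Q/e_1Q$, so we can repeat the argument. We get $\mathrm{Tor}^E_{>0}(k,Q)=0$, which implies that the graded module $Q$ is free. ∎

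For $U$ spanned by letters, let $\mathfrak A(U)$ be the span of the words in those letters.

**Lemma 4.** *Suppose $\mathfrak A(U)\subset\mathfrak A(W)$ are subalgebras. Let $K\subset\mathfrak A(W)$ be spanned by $1$ and the words whose first letter is not in $U$. Then multiplication $\mathfrak A(U)\otimes K\to\mathfrak A(W)$ is bijective.*

*Proof.* Every word is uniquely a concatenation $uv$ of words $u\in\mathfrak A(U)$ and $v\in K$. The product $u*v$ is $uv$ plus words in which the first letter outside $U$ occurs earlier. So the map is unitriangular. ∎

Define subcoalgebras $L^\circ\subset L\subset T(Y)$ by their duals:
$$(L^\circ)^*=\mathfrak S/(y_s:s\in c),\qquad L^*=\mathfrak S/(y_s:s\ne t).$$
From now on $L$ denotes this subcoalgebra.

The transpose of left shuffle multiplication by $y_s$ is the odd derivation $\partial_s$ of the tensor algebra $T(Y)$ with $\partial_sy_s=1$ and $\partial_s y_u=0$ for $u\ne s$. These derivations anticommute and square to zero, and
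$$L^\circ=\bigcap_s\ker\partial_s,\qquad L=\bigcap_{s\ne t}\ker\partial_s.$$
Writing $v=(v-y_t\partial_tv)+y_t\partial_tv$ shows that
$$L=L^\circ\oplus y_tL^\circ.\tag{2}$$

**Proposition 5.** *The homology of $\hat I(L,R)$ is supported in $i\ge m$.*

*Proof.* The factor $R$ has nonnegative degree and no $y$-letters. After filtering by its weight, it suffices to treat $\hat I(L,k)$. The dual of this complex is the summand with support $G$ of the normalized bar complex of $(L^*,\mathfrak A,k)$. Here $\mathfrak A$ acts on $L^*$ through the projection to $\mathfrak S$.

*Step 1: a filtration.* Call a word *essential* if it contains an $x$- or $z$-letter. Its *skeleton* is obtained by deleting the $y$-letters. Filter the bar complex by the number $p$ of essential words.

In the associated graded complex, two essential words are never multiplied. So the sequence of skeleta $a^1,\dots,a^p$ is preserved, and their $x$-subscripts generate $G$. Let $M_j$ be the $\mathfrak S$-bimodule spanned by the words with skeleton $a^j$. The summand belonging to $a^1,\dots,a^p$ is the iterated bar complex computing
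$$L^*\otimes^{\mathbf L}_{\mathfrak S}M_1\otimes^{\mathbf L}_{\mathfrak S}\cdots\otimes^{\mathbf L}_{\mathfrak S}M_p\otimes^{\mathbf L}_{\mathfrak S}k.\tag{3}$$
Its Tor-degree is the number of inessential middle factors.

A tensor whose middle factors are all essential has $i\ge m$, since each of those factors has a letter that is not a $y$. So it suffices to show that (3) is concentrated in Tor-degree zero.

*Step 2: the bimodules.* Let $a^j=a_1\cdots a_l$. Identify $M_j$ with $\mathfrak S^{\otimes(l+1)}$ by
$$u_0a_1u_1\cdots a_lu_l\ \longmapsto\ \pm\,u_0\otimes\cdots\otimes u_l,$$
using the Koszul sign for moving the $a$'s to the front.

The right action is multiplication by the iterated deconcatenation $\rho_j:\mathfrak S\to\mathfrak S^{\otimes(l+1)}$. The left action is multiplication by
$$\lambda_j(v)=(-1)^{|v||a^j|}(1\otimes g_1^{-1}\otimes\cdots\otimes g_l^{-1})\rho_j(v),\qquad g_e=\overline{a_1\cdots a_e}.$$
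Both $\rho_j$ and $\lambda_j$ are algebra maps.

The algebra map $\mathfrak S^{\otimes l}\otimes\mathfrak S\to M_j$ given by $u\otimes v\mapsto(u\otimes1)\rho_j(v)$ is unitriangular with respect to the length of the last factor. Hence it is bijective, and $M_j$ is free as a right $\mathfrak S$-module. So (3) equals $L^*\otimes_{\mathfrak S}^{\mathbf L}Q$, where
$$Q=M_1\otimes_{\mathfrak S}\cdots\otimes_{\mathfrak S}M_p\otimes_{\mathfrak S}k.$$
The same isomorphisms show that $Q$ is a tensor power of $\mathfrak S$ as a graded algebra.

*Step 3: the invariant sum.* Suppose $v_0\in Y$ maps to zero in $Q$ under $\lambda_1$. By the presentation of the degree one part of $Q$, there are $v_1,\dots,v_p\in Y$ with $\lambda_j(v_{j-1})=\rho_j(v_j)$ for all $j$. Written out, this is
$$\pm(v_{j-1},\,g_1^{-1}v_{j-1},\dots,g_l^{-1}v_{j-1})=(v_j,\dots,v_j).$$
Thus every $v_j=\pm v_0$, and $v_0$ is fixed by every $x$-subscript in the skeleta. These generate $G$, which is transitive on $c$. Hence $v_0$ is a multiple of $\sum_sy_s$.

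The $y_s$ with $s\ne t$ therefore have linearly independent images in $Q$. Let $E$ be the exterior algebra on them. By Lemma 3, both $\mathfrak S$ and $Q$ are free over $E$. Since $L^*=k\otimes_E\mathfrak S$, the complex $L^*\otimes^{\mathbf L}_{\mathfrak S}Q=k\otimes^{\mathbf L}_EQ$ is concentrated in Tor-degree zero. ∎

**Proposition 6.** *The homology of $\hat I(L,R)$ is supported in $i\ge n-2m-h$.*

*Proof.* Elements of $L$ have $n=2m$ and nonnegative degree. After filtering by the weight of the $L$-factor, it suffices to treat $\hat I\otimes_\tau R$. There $i=n-m-r$, so we must show that the homology is supported in $r\le m+h$.

Let $\pi\le G$ be generated by a subset of $c$. Let $\hat A_\pi$ be the quotient of $\hat A$ by the tensors whose support is not contained in $\pi$. We claim that
$$H(\hat A_\pi\otimes_\tau R)\ \text{ is supported in } r\le m.\tag{4}$$

Let $U$ be spanned by $Z$ and the $x_s$ with $s\in\pi$, and let $W=U\oplus Y$. The dual of the homology in (4) is $\mathrm{Tor}_r^{\mathfrak A(W)}(k,\mathfrak A(X\oplus Z))$, where $\mathfrak A(W)$ acts through its quotient $\mathfrak A(U)$. By Lemma 4, $\mathfrak A(X\oplus Z)$ is free over $\mathfrak A(U)$ on a basis with no $y$-letters. So we may replace it by $\mathfrak A(U)$.

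Apply Lemma 4 to $U\subset W$. Now $K$ is spanned by $1$ and the words beginning with a $y$-letter, so it is a subalgebra. The lemma shows that $\mathfrak A(W)$ is a free right $K$-module, with $\mathfrak A(W)\otimes_Kk=\mathfrak A(U)$. Hence
$$\mathrm{Tor}_r^{\mathfrak A(W)}(k,\mathfrak A(U))=\mathrm{Tor}^K_r(k,k).$$
Every nonempty word of $K$ contains a $y$-letter, so this group is supported in $m\ge r$. This proves (4).

Let $P$ be the poset of proper subgroups of $G$ generated by subsets of $c$. Its chains have at most $h$ elements. Alternating sums of quotient maps give a sequence of right dg $\hat A$-modules
$$0\to\hat I\to\hat A\to\bigoplus_{\pi_0\in P}\hat A_{\pi_0}\to\bigoplus_{\pi_0<\pi_1}\hat A_{\pi_0}\to\cdots\to\bigoplus_{\pi_0<\dots<\pi_{h-1}}\hat A_{\pi_0}\to0 .$$
It is exact. This is clear on tensors with support $G$. On a tensor with support $\pi\ne G$, it is the augmented cochain complex of the poset $P_{\ge\pi}$, which has a least element.

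Apply the exact functor $-\otimes_\tau R$. This resolves $\hat I\otimes_\tau R$ by $h+1$ complexes satisfying (4). The long exact sequences give $r\le m+h$. ∎

Combining the two propositions gives $n\le i+2m+h\le 3i+h$. That is,
$$H(\hat I(L,R))\ \text{ is supported in } n\le 3i+h.\tag{5}$$

## 4. The algebra in which squares are killed

Recall that $B$ is the cobar construction of $R$ with $\alpha=1$. In $R$, degree equals weight. The differentials of $[z_s]$ and $[x_sx_u]$ are the defining relations of $\Lambda$, so $H_0(B)=\Lambda$.

**Proposition 7.** *$H(B)$ is supported in $n\le\mu i+f$.*

*Proof.* Let $F=\Lambda\otimes_\tau R$, so that $F_q=\Lambda\otimes R_q$. Up to a sign depending only on the weights, its differential is
$$\lambda\otimes a\ \longmapsto\ \sum_s\lambda s\otimes\nabla_sa,$$
where $x_s\otimes\nabla_sa$ is the component of $\Delta a$ with first factor $x_s$. We have $H_0(F)=k$. Since $R_2$ maps onto the defining relations of $\Lambda$, we also have $H_1(F)=0$. We claim that
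$$H_q(F)\ \text{ has weights at most }\mu(q-1)\quad\text{for } q\ge2.\tag{6}$$

If $\mu=f+2$, this holds because $F_q$ has weights at most $q+f\le(f+2)(q-1)$.

Suppose instead that $\Lambda$ is Koszul. For $u\in c$, define $\eta(\lambda\otimes a)=(-1)^{|a|}\lambda\otimes ax_u$. Since $\Delta$ is multiplicative, $\eta$ is a null-homotopy of
$$\lambda\otimes a\ \longmapsto\ \lambda\cdot(\bar au\bar a^{-1})\otimes a=(\sigma u\sigma^{-1})\cdot\lambda\otimes a,\qquad \sigma=\bar\lambda\bar a.$$
The differential preserves $\sigma$, and $u$ is arbitrary. So every generator of $\Lambda$ acts as zero on $H(F)$.

The complex $F$ consists of free left $\Lambda$-modules, and $k\otimes_\Lambda F=R$ has zero differential. We obtain a spectral sequence
$$E^2_{p,q}=\mathrm{Tor}^\Lambda_p(k,k)\otimes H_q(F)\ \Longrightarrow\ R_{p+q},$$
in which $\mathrm{Tor}_p^\Lambda(k,k)$ has weight $p$.

We show by induction that $H_q(F)=E^2_{0,q}$ has weights at most $2q-1$ for $q\ge2$. Classes that survive have weight $q$. The rest are accounted for by differentials from the positions $(p,q-p+1)$ with $p\ge2$. There are three cases.

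* If $q-p+1=0$, the source has weight $q+1\le2q-1$.
* If $q-p+1=1$, the source is zero.
* Otherwise it has weights at most $p+2(q-p+1)-1\le2q-1$.

Since $2q-1\le3(q-1)$ for $q\ge2$, this proves (6).

Let $J=\ker(B\to\Lambda)$. Since $B\otimes_\tau R\simeq k$, we have $H_j(J\otimes_\tau R)=H_{j+1}(F)$ for $j\ge0$. This group is zero for $j=0$ and has weights at most $\mu j$ for $j\ge1$.

For $i\ge1$ we have $H_i(B)=H_i(J)$. By Lemma 2, each of its weights occurs in $H_j(J\otimes_\tau R)\otimes H_{i-j}(B)$ for some $j\ge1$. Since $H_0(B)=\Lambda$ has weights at most $f$, the proposition follows by induction on $i$. ∎

**Proposition 8.** *For $\alpha=\beta=1$, the homology of $\hat I(L,k)$ is supported in $n\le\mu i+\kappa$.*

*Proof.* Filter by the number of $y$-letters. The associated graded complex $N$ is $\hat I(L,k)$ for $(\alpha,\beta)=(1,0)$, and it is a right dg $B$-module.

Filter $N\otimes_\tau R$ by the number of $x$-letters. The associated graded complex is $\hat I(L,R)$ for $(\alpha,\beta)=(0,0)$. By (5), $H(N\otimes_\tau R)$ is supported in $n\le3i+h\le\mu i+h$. Now apply Lemma 2 and Proposition 7. ∎

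## 5. Proof of Theorem B

In this section $\alpha=\beta=1$. Let $\mathcal C$ be the mapping cone of right multiplication by $[y_t]$ on $\hat I$, weighted by the target. It is a left dg $\hat A$-module.

**Lemma 9.** *There is an isomorphism of complexes $L^\circ\otimes_\tau\mathcal C\cong\hat I(L,k)$.*

*Proof.* Let $\mathbf y_r\in\mathsf H^{\otimes(r+1)}$ be the sum of the $r+1$ tensors $1\otimes\cdots\otimes y_t\otimes\cdots\otimes1$. For $u\in\hat I(L^\circ,k)$ with $r$ middle factors, put
$$\eta(u)=(-1)^r\,\mathbf y_ru.$$
This inserts $y_t$ at the start of each factor in turn. No subscript changes, because $y_t$ has trivial monodromy. By (2), $\eta(u)\in\hat I(L,k)$.

For $j\le r$ we have $\Delta_j(\mathbf y_ru)=\mathbf y_{r+1}\Delta_ju$. Also
$$\mathbf y_ru\otimes1=\mathbf y_{r+1}(u\otimes1)-(-1)^{|u|}u\otimes y_t,\qquad \delta(\mathbf y_ru)=-\mathbf y_r\,\delta u.$$
Together these give
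$$(D\eta+\eta D)(u)=(-1)^{|u|}u\otimes y_t=u\cdot[y_t].$$

The complex $L^\circ\otimes_\tau\mathcal C$ is the cone of $u\mapsto u\cdot[y_t]$ on $\hat I(L^\circ,k)$. So $(u,v)\mapsto u+\eta(v)$ is a chain map from it to $\hat I(L,k)$. Modulo $\hat I(L^\circ,k)$, the map $\eta$ multiplies the first factor by $\pm y_t$. By (2), the chain map is bijective. ∎

It remains to remove the factor $L^\circ$. Write $L_j^\circ$ for its part of word length $j$, which has weight $2j$ and degree $j$. Then $L^\circ_0=k$ and $L^\circ_1=0$. The space $L_2^\circ$ is spanned by the primitive elements $y_sy_s$ and $y_sy_u+y_uy_s$.

**Lemma 10.** *For $\theta\in L^\circ_2$, the class of $[\theta]$ lies in $\sum_sH_{3,1}(\hat A)\cdot[x_s]$.*

*Proof.* The cycle $[y_sy_s]$ comes from the algebra $\hat A$ of the group $\langle s\rangle$. By Lemma 1 and (1), that algebra has $H_{4,1}=H_1(B_4;k)$, which is the image of $H_1(B_3;k)$ under stabilization. This proves the lemma for $y_sy_s$.

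For the other generators, write $x=x_u$, $z=z_u$, $y=y_s$ and $y'=y_{usu}$. The elements $xx$ and $\gamma=xy+yx+xy'+y'x$ are primitive. With $\Delta'$ the reduced coproduct, direct expansion gives
$$\begin{aligned}
(\Delta'+\delta)(zy-yz)&=(y_uy_s+y_sy_u)-(xy'+yx)\otimes x+x\otimes(xy+yx),\\
\Delta'(xyx)&=x\otimes(xy+yx)+(xy+y'x)\otimes x-y'\otimes xx-xx\otimes y,\\
\Delta'(y'xx)&=y'\otimes xx+xx\otimes y'.
\end{aligned}$$
Subtracting the last two lines from the first, we get
$$-D[zy-yz-xyx-y'xx]=[y_uy_s+y_sy_u]-\gamma\otimes x+xx\otimes(y-y').$$
So $[y_uy_s+y_sy_u]$ is homologous to $[\gamma][x]-[xx][y-y']$. Each $[y_v]$ is homologous to $[x_v]^2$, which finishes the proof. ∎

**Claim.** *$H_{n,i}(\mathcal C)=0$ for $n>\mu i+\kappa$.*

Suppose not, and choose a counterexample $(n,i)$ with $i$ minimal. Filter $L^\circ\otimes_\tau\mathcal C$ by the length of the first factor. The spectral sequence has $E^1=\bigoplus_jL^\circ_j\otimes H(\mathcal C)$.

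No differential leaves the column $j=0$. A differential into $H_{n,i}(\mathcal C)$ in that column starts from a subquotient of
$$L^\circ_j\otimes H_{n-2j,\;i-j+1}(\mathcal C).$$
All of these differentials vanish.

* For $j=1$, we have $L_1^\circ=0$.
* For $j\ge3$, we have $2j\le\mu(j-1)$. So $n-2j>\mu(i-j+1)+\kappa$, and the source is zero by minimality of $i$.
* For $j=2$, the differential is $\theta\otimes v\mapsto\pm[\theta]\cdot v$. Each $[x_s]\cdot v$ lies in $H_{n-3,\,i-1}(\mathcal C)$, which is zero by minimality. By Lemma 10, $[\theta]\cdot v=0$.

Thus $H_{n,i}(\mathcal C)$ injects into $H_{n,i}(L^\circ\otimes_\tau\mathcal C)$. That group is zero by Lemma 9 and Proposition 8. This contradiction proves the claim.

By Lemma 1 and (1), the claim says that the double stabilization $\mathrm{CHur}_{n-2}\to\mathrm{CHur}_n$ has zero relative homology in degree $i$ when $n>\mu i+\kappa$. This holds over every field. The integral groups are finitely generated, so it holds over $\mathbb Z$.

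If $n\ge\mu i+\kappa$, then $H_i(\mathrm{CHur}_{n-1})\to H_i(\mathrm{CHur}_{n+1})$ is surjective. If $n\ge\mu(i+1)+\kappa-1$, then $H_i(\mathrm{CHur}_n)\to H_i(\mathrm{CHur}_{n+2})$ is injective. The single stabilization $H_i(\mathrm{CHur}_n)\to H_i(\mathrm{CHur}_{n+1})$ is the second step of the first map and the first step of the second. Theorem B follows. ∎

## 6. Theorem A and its consequences

### Proof of Theorem A

We assign a height to each element of $c$. For $S_d$, the transposition $(a\,b)$ has height $\max(a,b)$. For the dihedral group, index the reflections as $s_a$ with $a\in\mathbb Z/\ell$. Give $s_0$ height $1$ and the others height $2$.

In both cases, if $s\ne u$ and $\mathrm{ht}(s)\ge\mathrm{ht}(u)$, then $s\cdot u$ equals in $\Lambda$ a product whose first letter has height less than $\mathrm{ht}(s)$.

* For $S_d$ with $\mathrm{ht}(s)>\mathrm{ht}(u)$, use $s\cdot u=u\cdot(usu)$.
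* For $S_d$ with equal heights $e$, use $(a\,e)\cdot(b\,e)=(a\,b)\cdot(a\,e)$.
* For the dihedral group, iterate $s_a\cdot s_b=s_{2a-b}\cdot s_a$. Since $\ell$ is prime, the first letter eventually becomes $s_0$.

These rules and $s\cdot s=0$ decrease words lexicographically, for any order on $c$ refining height. So the words of strictly increasing height span $\Lambda$. There are exactly $|G|$ such words.

On the other hand, $\Lambda$ surjects onto the associated graded algebra of $kG$ for the word length filtration, which has dimension $|G|$. So these words form a Poincaré–Birkhoff–Witt basis, and $\Lambda$ is Koszul by Priddy's theorem [P].

For $S_d$ this gives $f=d-1$. Subgroups generated by transpositions correspond to set partitions, so $h=d-1$. For the dihedral group, $f=h=2$. Apply Theorem B with $\mu=3$. ∎

Landesman and Levy proved that, for $n$ large in terms of $i$, each component $\mathcal Z$ of $\mathrm{CHur}_n$ satisfies
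$$H_i(\mathcal Z;\mathbb Z[1/|G|])\xrightarrow{\ \sim\ }H_i(\mathrm{Conf}_n;\mathbb Z[1/|G|])\tag{7}$$
[LL, Theorem 1.4.2]. By Arnold [A], $H_i(\mathrm{Conf}_n;\mathbb Z)$ is stable for $n\ge2i$, and $\mathrm{Conf}_n$ has the rational homology of a circle for $n\ge2$. Stabilization commutes with the maps to configuration spaces. Hence, for the groups of Theorem A, **(7) holds as soon as $n\ge3i+\kappa+2$.**

### Proof of Corollary C

Let $n=2g+2d-2$, so that $3i\le2g-2$ means $n\ge3i+2d$. Let $\mathcal P$ be the space of $n$ unordered points in $\mathbb P^1$. The connected, simply branched, degree $d$ covers of a fixed $\mathbb P^1$ form a finite covering space of $\mathcal P$. The direct image of its constant sheaf splits as $\mathbb Q\oplus\mathcal L$.

The configurations containing $\infty$ form a smooth divisor $\mathrm{Conf}_{n-1}\subset\mathcal P$, with complement $\mathrm{Conf}_n$. The transitive factorizations of a given permutation into a given number of transpositions form a single braid orbit [K]. So over each of the two pieces, the covering is a finite quotient of one component of $\mathrm{CHur}_n$ or $\mathrm{CHur}_{n-1}$.

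By (7), for $3i\le 2g-2$ both outer terms of the Gysin sequence
$$H^{i-2}(\mathrm{Conf}_{n-1};\mathcal L)\to H^i(\mathcal P;\mathcal L)\to H^i(\mathrm{Conf}_n;\mathcal L)$$
vanish. Hence so does the middle term. The spectral sequence for $[\mathcal P/\mathrm{PGL}_2]\to B\mathrm{PGL}_2$ gives the same vanishing on the quotient stack.

In this range, therefore, $H^i(\mathcal H_{d,g};\mathbb Q)=H^i(M_{0,n}/S_n;\mathbb Q)$. The last group injects into the cohomology of $M_{0,n}/S_{n-1}=\mathrm{Conf}_{n-1}/\mathrm{Aff}(\mathbb C)$, which is rationally acyclic by Arnold's computation. ∎

### Counting function fields

Let $G$ be as in Theorem A, with $d\ge3$ in the symmetric case. Then $\kappa=2d-2$ for $S_d$, and $\kappa=4$ for the dihedral group. Let $\mathsf{Hn}_n$ be the Hurwitz scheme over $\mathbb Z[1/|G|]$ of [EVW, §7]. It is finite étale over $\mathrm{Conf}_n$, with complex points $\mathrm{CHur}_n/G$. For $S_d$, its $\mathbb F_q$-points correspond to the geometrically connected degree $d$ extensions of $\mathbb F_q(T)$ whose discriminant over $\mathbb F_q[T]$ is squarefree of degree $n$.

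**Corollary D.** *Let $q$ be prime to $|G|$ and let $n\ge\kappa+5$. Let $\nu$ be the number of geometric components of $\mathsf{Hn}_n\otimes\mathbb F_q$ fixed by Frobenius. Then*
$$\big|\#\mathsf{Hn}_n(\mathbb F_q)-\nu\,(q^n-q^{n-1})\big|\le(2|c|)^n\,q^{(5n+\kappa+2)/6}.$$
*In particular, for fixed $q\ge(2|c|)^{1/\varepsilon}$ the error is $O\big((q^n)^{5/6+\varepsilon}\big)$.*

*Proof.* For large primes $p$, the geometric fibre and the complex fibre have the same cohomology with $\mathbb Z/p$ coefficients [EVW, §7]. Each geometric component contains the $p$-adic cohomology of $\mathrm{Conf}_n$ as a summand. By (7), it has no other cohomology in degrees $3i\le n-\kappa-2$. In the trace formula, these degrees contribute $\nu(q^n-q^{n-1})$.

By (1), the sum of the Betti numbers is at most $(2|c|)^n$. By Deligne's bound, the Frobenius eigenvalues on $H_c^{2n-i}$ have absolute value at most $q^{n-i/2}$. In the remaining degrees this is at most $q^{(5n+\kappa+2)/6}$. ∎

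Secondary terms with exponent $5/6$ are known in the counts of cubic and quartic extensions, through parametrizations of rings of small rank (see the introduction of [Ma]). Corollary D bounds the error by this exponent, up to $\varepsilon$, in every degree. In the dihedral case these counts govern the $\mathbb Z/\ell$-moment of the Cohen–Lenstra heuristics. There the power saving $1/6$ replaces Ma's general saving $1/10$, although Ma's computations do better for some small $\ell$.
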